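\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newcommand{\GCH}{{\rm GCH}}
\newcommand{\ZFC}{{\rm ZFC}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\J}{{\mathbb J}}
\newcommand{\restrict}{\upharpoonright}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{sublemma}{Sublemma}[theorem]

\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}


\begin{document}

\title[Easton's Theorem and strongly compact cardinals]{The failure of Easton's Theorem in the presence of strongly compact cardinals}
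\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
From a supercompact cardinal I construct two models, each with a strongly compact cardinal $\kappa$. The first satisfies $\GCH$, and $\kappa$ fails to be strongly compact in every cofinality-preserving outer model in which $2^\gamma=\gamma^{++}$ for all regular $\gamma$. Thus the versions of Easton's Theorem known for supercompact, strong and Woodin cardinals have no analogue for strongly compact cardinals. In the second model $2^\kappa>\kappa^+$, and this remains true in every outer model that keeps $\kappa$ strongly compact and preserves stationary sets of ordinals of countable cofinality. No proper forcing, and no forcing with a closure point below $\kappa$, can force $\GCH$ at $\kappa$ and preserve its strong compactness. For these classes of forcing, this answers a question of Apter, Dimopoulos and Usuba.
\end{abstract}

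\maketitle

\section{Introduction}

An \emph{Easton function} is a nondecreasing map $F$ from the regular cardinals to the cardinals such that $\cf(F(\gamma))>\gamma$ for all $\gamma$. An outer model \emph{realizes} $F$ if it has the same cofinalities as the ground model and satisfies $2^\gamma=F(\gamma)$ for all regular $\gamma$. Over a model of $\GCH$, every Easton function can be realized by forcing \cite{Easton}, and much work has gone into doing this without destroying large cardinals. Locally definable Easton functions can be realized while preserving supercompact cardinals, by Menas \cite{Menas}, and while preserving strong cardinals, by Friedman and Honzik \cite{FH}. Cody \cite{Cody} showed that a Woodin cardinal only needs to be closed under $F$. There are similar theorems for Ramsey cardinals \cite{CG} and Shelah cardinals \cite{GolShelah}. The function $\gamma\mapsto\gamma^{++}$ is a basic example to which these results apply. Strong compactness is missing from the list.

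\begin{question}\label{question}
Let $\kappa$ be strongly compact.
\begin{enumerate}
\item[(a)] Assuming $\GCH$, can one realize a simple Easton function, such as $\gamma\mapsto\gamma^{++}$, and preserve the strong compactness of $\kappa$?
\item[(b)] Can one force $\GCH$, or just $2^\kappa=\kappa^+$, and preserve the strong compactness of $\kappa$?
\end{enumerate}
\end{question}

Dimopoulos records both problems after Question 5.6 of \cite{Dim}. Apter, Dimopoulos and Usuba \cite{ADU} single out (b) as a fundamental open question. Their paper contains the main positive result known from strong compactness alone, Usuba's theorem that $2^\kappa$ can always be made as large as desired. Recently You \cite{You} answered a question of Woodin by proving that $\GCH$ below a strongly compact cardinal implies $\GCH$ everywhere, so that in this respect strongly compact cardinals behave like supercompact ones.

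There are also limitative results. Hamkins and Shelah \cite{HS} showed that after small forcing, nontrivial ${<}\kappa$-closed forcing destroys the strong compactness of $\kappa$. Hamkins \cite{Lottery} and Apter and Hamkins \cite{AH} showed that a Laver-style preparation can protect $\kappa$ against collapses onto $\kappa$ only if $\kappa$ had some supercompactness to begin with. These results do not decide (b), where one is free to prepare the universe first and need not collapse $\kappa^+$.

I will show that the answer to (a) is no. The answer to (b) is also no for the following class of extensions. Throughout, an outer model is a larger transitive model of $\ZFC$ with the same ordinals, such as a set or class forcing extension.

\begin{definition}\label{defpreserve}
Let $\rho$ be an infinite cardinal. An outer model $W$ of $V$ \emph{preserves stationary sets above $\rho$} if, whenever $\nu>\rho$ is regular in $V$ and $S\in V$ is a stationary subset of $\nu$ consisting of ordinals of cofinality $\omega$, the set $S$ meets every club subset of $\nu$ in $W$.
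\end{definition}

Proper forcing preserves stationary sets above $\omega$. Forcing of size at most $\rho$ followed by proper forcing preserves stationary sets above $\rho$, and this includes all forcing with a closure point at $\rho$ in the sense of \cite{Approx}. The same holds for a class forcing extension each of whose sets lies in an intermediate extension of this kind. So the definition covers the usual iterations and products for forcing $\GCH$, together with any Laver or lottery preparation that precedes them.

Write $\iota(\gamma)$ for the least inaccessible cardinal above $\gamma$.

\begin{theorem}\label{theoremmain}
Suppose $\GCH$ holds, $\kappa$ is supercompact, and no cardinal above $\kappa$ is inaccessible. Then there is a set forcing extension $\bar V$ in which $\GCH$ holds and $\kappa$ is strongly compact, and such that the following hold for every outer model $W$ of $\bar V$ in which $\kappa$ is strongly compact.
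\begin{enumerate}
\item If $2^\kappa>\kappa^+$ in $W$, then $(2^\gamma)^W\geq\iota(\gamma)^{\bar V}$ for unboundedly many inaccessible $\gamma<\kappa$.
\item If $W$ preserves stationary sets of $\bar V$ above some $\rho<\kappa$, then $(\kappa^{+k})^{\bar V}$ is a cardinal of $W$ for every $k<\omega$.
\end{enumerate}
\end{theorem}

The hypotheses are consistent relative to a supercompact cardinal: force $\GCH$ as in \cite{Menas}, and cut the universe at $\iota(\kappa)$ if it exists. Part (1) puts no restriction on how $W$ is obtained, and it immediately settles Question \ref{question}(a).

\begin{corollary}\label{coreaston}
In $\bar V$, let $F$ be an Easton function such that $F(\kappa)>\kappa^+$ and $F(\gamma)<\iota(\gamma)$ for all inaccessible $\gamma<\kappa$, for instance $F(\gamma)=\gamma^{++}$. Then $\kappa$ is not strongly compact in any outer model that realizes $F$.
\end{corollary}

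Part (2), combined with Usuba's theorem, gives a strongly compact cardinal at which $\GCH$ cannot be restored.

\begin{theorem}\label{theoremgch}
Assume the hypotheses of Theorem \ref{theoremmain}, and let $2\leq n<\omega$. Then there is a set forcing extension $\widetilde V$ in which $\kappa$ is strongly compact, $2^\kappa=\kappa^{+n}$, and the following hold.
\begin{enumerate}
\item If $\kappa$ is strongly compact in an outer model $W$ that preserves stationary sets above some $\rho<\kappa$, then $W$ satisfies $2^\kappa\geq\kappa^{+n}$.
\item No outer model that preserves stationary sets above $\omega$ satisfies ``$\GCH$ holds and there is a strongly compact cardinal.''
\end{enumerate}
\end{theorem}

Since $\Add(\kappa^+,1)$ forces $2^\kappa=\kappa^+$, it follows that no proper preparation of $\widetilde V$ makes the strong compactness of $\kappa$ indestructible by $\Add(\kappa^+,1)$. I do not know whether the assumption on stationary sets can be dropped from Theorem \ref{theoremgch}. I also leave open whether the consistency of a strongly compact cardinal implies that of a strongly compact cardinal together with $\GCH$.

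The main new tool is an object that I call a \emph{lock} (Definition \ref{deflock}). A lock at $\mu$ is compatible with strong compactness, but it becomes a counterexample to diagonal stationary reflection once $\mu^+$ is collapsed onto $\mu$. Locks are obtained in two steps. A first forcing preserves supercompactness and adds stationary sets whose reflection follows a prescribed pattern. A Magidor iteration \cite{Magidor} then changes a cofinality in this pattern to $\omega$. Following a preparation with Prikry forcing goes back to Apter and Gitik \cite{AG}. For a different separation of strong compactness from a reflection property of supercompact cardinals, see Sakai and Torres \cite{ST}.

Part (1) of Theorem \ref{theoremmain} uses square sequences below $\kappa$. Apter \cite{Apter} produced a model in which the least measurable cardinal is strongly compact and $\square_{\gamma^+}$ holds for every other inaccessible $\gamma$. Below $\kappa$, the pattern of squares used here extends his. What is new in part (1) is that such a pattern constrains the continuum function of every outer model.

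\section{Preliminaries for the Proof of Theorem \ref{theoremmain}}

\subsection{Lifting embeddings}

Consider the game in which two players take turns building a descending sequence of conditions of length $\mu+1$, with the second player moving at limit stages. A poset is \emph{${\leq}\mu$-strategically closed} if the second player has a strategy that always allows her to move. Such a poset adds no $\mu$-sequences of ordinals. The following facts are standard; see \cite{Cummings}.

\begin{fact}\label{factstandard}\
\begin{enumerate}
\item Suppose an Easton support iteration is factored as $\P*\dot\P'$, where $\P$ has a dense set of size at most $\mu$. If every nontrivial stage of $\dot\P'$ has index at least $\mu$ and is ${\leq}\mu$-strategically closed, then $\dot\P'$ is forced to be ${\leq}\mu$-strategically closed.
\item Suppose $M$ is an inner model with $M^\theta\subseteq M$, and $G$ is $V$-generic for $\P\in M$. If $\P$ has a dense set of size at most $\theta$, or is ${\leq}\theta$-strategically closed in $M$, then $M[G]^\theta\subseteq M[G]$ in $V[G]$. In the second case $\P$ is also ${\leq}\theta$-strategically closed in $V$.
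\item If $j:V\to M$ is elementary, $G$ is $V$-generic for $\P$, and $G'\supseteq j[G]$ is $M$-generic for $j(\P)$, then $j$ lifts to an elementary embedding of $V[G]$ into $M[G']$.
\end{enumerate}
\end{fact}

A \emph{$\square_\mu$-sequence} is a sequence $\langle C_\eta\mid\eta<\mu^+\text{ a limit}\rangle$ such that $C_\eta$ is club in $\eta$, $\otp(C_\eta)\leq\mu$, and $C_\xi=C_\eta\cap\xi$ for each limit point $\xi$ of $C_\eta$. Let $\J_\mu$ be Jensen's poset for adding such a sequence by initial segments. It has size $2^\mu$ and is ${\leq}\mu$-strategically closed \cite[Section 6]{CFM}.

\subsection{Diagonal reflection and locks}

If $\kappa$ is strongly compact, then every regular $\lambda\geq\kappa$ carries a uniform $\kappa$-complete ultrafilter. This is the only consequence of strong compactness that I use in outer models. The next lemma is a standard argument of the kind introduced by Solovay \cite{Solovay}. Its conclusion is a form of the principle $\mathsf{uDSR}$ of Fuchs and Lambie-Hanson \cite{FLH}.

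\begin{lemma}\label{lemmareflection}
Let $\rho$ be an infinite ordinal, and suppose the regular cardinal $\lambda$ carries a uniform $|\rho|^+$-complete ultrafilter. Let $C\subseteq\lambda$ be club, and for $\alpha<\lambda$ let $T_\alpha\subseteq\lambda$ be a stationary set of ordinals of cofinality $\omega$. Then there is a $\zeta\in C$ with $\cf(\zeta)>\rho$ such that $T_\alpha\cap\zeta$ is stationary in $\zeta$ for unboundedly many $\alpha<\zeta$.
\end{lemma}

\begin{proof}
Let $j:V\to N$ be the ultrapower embedding and put $\zeta=\sup j[\lambda]$. By uniformity $\zeta<j(\lambda)$, so $\zeta\in j(C)$. Also $\cf^N(\zeta)\geq\lambda>\rho=j(\rho)$. On limit ordinals, the map $\xi\mapsto\sup j[\xi]$ is increasing, continuous and cofinal in $\zeta$. It agrees with $j$ at ordinals of cofinality $\omega$. Hence $j[T_\alpha]$ is stationary in $\zeta$, and so $j(T_\alpha)\cap\zeta$ is stationary in $N$. This set is the trace on $\zeta$ of the term of $j(\vec T)$ with index $j(\alpha)$, and these indices are unbounded in $\zeta$. Now apply elementarity.
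\end{proof}

By a \emph{coloring} I mean an ordinal-valued function $h$ whose domain is a set of ordinals of cofinality $\omega$. For $\eta$ of uncountable cofinality, let
\[
R_h(\eta)=\{\beta\mid h^{-1}\{\beta\}\cap\eta\text{ is stationary in }\eta\}
\]
be the set of colors that reflect at $\eta$. For a set $R$ of ordinals, $\cf(R)$ denotes the least size of a cofinal subset of $R$.

The set $R_h(\eta)$ can only shrink in an outer model in which $\eta$ still has uncountable cofinality. It is unchanged if that model preserves the stationary subsets of $\nu=\cf^V(\eta)$ that consist of ordinals of cofinality $\omega$. To see this, fix in $V$ a club in $\eta$ of order type $\nu$, and use it to identify subsets of $\eta$ with subsets of $\nu$.

\begin{definition}\label{deflock}
Let $\mu$ be regular and uncountable. A \emph{lock at $\mu$} is a coloring $h$ from a subset of $\mu^+$ to $\mu$ such that
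\begin{enumerate}
\item $h^{-1}\{\beta\}$ is stationary in $\mu^+$ for every $\beta<\mu$, and
\item $\cf(R_h(\eta))\leq\omega$ for every $\eta<\mu^+$ of uncountable cofinality.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemmalock}
Suppose that in $V$ there is a lock at $\mu>\rho$. Let $W$ be an outer model that preserves stationary sets above $\rho$, and suppose that $\mu$ and $(\mu^+)^V$ have the same cardinality $\lambda$ in $W$. Then in $W$, the cardinal $\lambda$ is regular and carries no uniform $|\rho|^+$-complete ultrafilter.
\end{lemma}

\begin{proof}
Let $h$ be the lock, and write $\mu^+$ for $(\mu^+)^V$. If $\nu$ is $\mu$ or $\mu^+$, then $V$ has $\nu$ many disjoint stationary subsets of $\nu$ consisting of ordinals of cofinality $\omega$. All of them meet a club of order type $\cf^W(\nu)$, so $\cf^W(\nu)=|\nu|^W=\lambda$. In particular $\lambda$ is regular in $W$.

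Work in $W$, and suppose that such an ultrafilter exists. Fix increasing, continuous, cofinal maps $e:\lambda\to\mu^+$ and $b:\lambda\to\mu$. For $\alpha<\lambda$ let
\[
T_\alpha=\{\xi<\lambda\mid \xi\text{ is a limit, } e(\xi)\in\dom(h)\text{ and }h(e(\xi))=b(\alpha)\}.
\]
Each $T_\alpha$ is a stationary set of ordinals of cofinality $\omega$. Let $C$ be the club of limit ordinals $\zeta<\lambda$ such that $h$ takes only values below $b(\zeta)$ on $e[\zeta]$. Choose $\zeta\in C$ by Lemma \ref{lemmareflection}, and put $\eta=e(\zeta)$.

Since $e[\zeta]$ is club in $\eta$, we have $R^W_h(\eta)\subseteq b(\zeta)$. On the other hand, $b(\alpha)\in R^W_h(\eta)$ for unboundedly many $\alpha<\zeta$. So $R_h^W(\eta)$ is cofinal in $b(\zeta)$, an ordinal of uncountable cofinality. But $\cf^V(\eta)\geq\cf^W(\zeta)>\rho$, so $R^W_h(\eta)=R^V_h(\eta)$. The latter set has a countable cofinal subset, which is a contradiction.
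\end{proof}

\begin{corollary}\label{corlock}
Suppose that in $V$ there is a lock at $\kappa^{+k}$ for every $k<\omega$. If $W$ preserves stationary sets above some $\rho<\kappa$, and $\kappa$ is strongly compact in $W$, then every $(\kappa^{+k})^V$ is a cardinal of $W$.
\end{corollary}

\begin{proof}
Otherwise, let $k$ be least such that $(\kappa^{+k+1})^V$ is collapsed. Lemma \ref{lemmalock}, with $\lambda=\mu=(\kappa^{+k})^V$, gives a regular cardinal $\lambda\geq\kappa$ of $W$ with no uniform $\kappa$-complete ultrafilter.
\end{proof}

\subsection{Iterations of tree Prikry forcing}

Let $\gamma$ be regular and uncountable. For $n<\omega$ let $U_n$ be a nonprincipal $\gamma$-complete ultrafilter on a set $I_n$. A condition in the associated \emph{tree forcing at $\gamma$} is a tree $T$ of finite sequences $t$ with $t(n)\in I_n$. It must have a node $s$, its \emph{stem}, which is comparable with every node, and for each $t\in T$ extending $s$ the set $\{x\mid t^\frown x\in T\}$ must belong to $U_{|t|}$. The order is inclusion. A \emph{direct extension} is an extension with the same stem, and is denoted by $\leq^*$. The trivial condition $1$ is the full tree.

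This forcing has the \emph{Prikry property}: given a sentence of the forcing language, every condition has a direct extension that decides it \cite[Section 1]{Gitik}. The case of varying fine ultrafilters, which I will use, is a strongly compact version of the forcing of Gitik and Sharon \cite{GS}; compare \cite{GolPrikry}. The forcing is also \emph{$\gamma$-directed}, by which I mean that fewer than $\gamma$ direct extensions of one condition always have a common direct extension. A $\gamma$-directed forcing with the Prikry property adds no bounded subsets of $\gamma$.

Let $A$ be a set of inaccessible cardinals. A \emph{Magidor iteration} on $A$ consists of posets $\R_\beta$ and, for $\gamma\in A$, an $\R_\gamma$-name $\dot\T_\gamma$ for a tree forcing at $\gamma$. A condition in $\R_\beta$ is a function $p$ on $A\cap\beta$ such that $p\restrict\gamma$ forces $p(\gamma)\in\dot\T_\gamma$ for all $\gamma$, and forces $p(\gamma)$ to have empty stem for all but finitely many $\gamma$. Put $q\leq p$ if $q\restrict\gamma$ forces $q(\gamma)\leq p(\gamma)$ for all $\gamma$, and define $\leq^*$ in the same way.

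\begin{fact}[{\cite{Magidor}, \cite[Section 6.1]{Gitik}}]\label{factmagidor}
Every Magidor iteration has the Prikry property. For $\alpha<\beta$, splitting conditions at $\alpha$ factors $\R_\beta$ as $\R_\alpha*\dot\R_{\alpha,\beta}$, where $\dot\R_{\alpha,\beta}$ names the Magidor iteration of the remaining stages.
\end{fact}

If $\gamma\leq\min(A\setminus\alpha)$, then $\dot\R_{\alpha,\beta}$ is forced to be $\gamma$-directed, as one sees by intersecting trees coordinatewise. The next lemma is Magidor's argument from \cite{Magidor}. I include the proof because it matters here that the ultrapower is allowed to force nontrivially at $\gamma$.

\begin{lemma}\label{lemmamagidor}
Suppose $\gamma$ is $\lambda$-strongly compact, where $\lambda\geq\gamma$. Let $\R_\gamma$ be a Magidor iteration with $\R_\alpha\in V_\gamma$ for all $\alpha<\gamma$, and let $H$ be $V$-generic for $\R_\gamma$. Then in $V[H]$, the cardinal $\gamma$ is regular and $(P_\gamma\lambda)^V$ carries a fine $\gamma$-complete ultrafilter.
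\end{lemma}

\begin{proof}
Let $j:V\to N$ be the ultrapower by a fine $\gamma$-complete ultrafilter on $I=P_\gamma\lambda$, and let $s=[\mathrm{id}]$. Since $V_{\gamma+1}\subseteq N$, the iteration $j(\R_\gamma)$ factors in $N$ as $\R_\gamma*\dot\R'$. In $N[H]$, the tail $\R'$ is $\gamma$-directed and has the Prikry property. For $p\in H$ we have $j(p)\restrict\gamma=p$. The rest of $j(p)$ gives a condition $t_p\leq^*1$ in $\R'$, because the finitely many coordinates at which $j(p)$ may have a nonempty stem lie below $\gamma$.

Regard $j(\R_\gamma)$-names as $\R'$-names in $N[H]$. For $X=\dot X^H\subseteq I$, put $X\in U$ if some $t\leq^*1$ in $\R'$ forces $s\in j(\dot X)$. This does not depend on the name. Indeed, if $p\in H$ forces $\dot X=\dot Y$, then $t_p$ forces $j(\dot X)=j(\dot Y)$, and $t$ and $t_p$ have a common direct extension. The same reasoning shows that $U$ is a proper filter. It is an ultrafilter by the Prikry property, and it is fine because $j[\lambda]\subseteq s$.

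Let $\dot Z$ name a sequence of members of $U$ of length $\delta<\gamma$. For each $\xi<\delta$, some $t_\xi\leq^*1$ forces $s\in j(\dot Z)(\xi)$. The sequence of the $t_\xi$ may be chosen in $N[H]$, so it has a lower bound $t\leq^*1$. As $j(\delta)=\delta$, the condition $t$ witnesses that the intersection of the sequence is in $U$. Finally, if $\gamma$ had a cofinal subset of order type less than $\gamma$ in $V[H]$, then by fineness and completeness some member of $I$ would contain it. This is impossible.
\end{proof}

\section{Proof of Theorem \ref{theoremmain}}

Assume that $\GCH$ holds, that $\kappa$ is supercompact, and that there is no inaccessible above $\kappa$. I will define extensions $V\subseteq V'\subseteq\bar V$. In $V'$ the cardinal $\kappa$ is still supercompact, and the required squares and colorings are present. Passing to $\bar V$ turns the colorings into locks.

\subsection{The first forcing}

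For $k<\omega$, call $\delta$ \emph{$k$-large} if $\delta$ is $\delta^{+k}$-supercompact. In particular, $0$-large means measurable. Let $\gamma$ be inaccessible and let $\eta$ have uncountable cofinality. A coloring $h$ is \emph{$(\gamma,k)$-admissible at $\eta$} if either $R_h(\eta)=\emptyset$, or there is a $k$-large $\delta<\gamma$ such that
\begin{equation}\label{eqadmissible}
\cf(\eta)=\delta^{+k+1}\quad\text{and}\quad\cf(R_h(\eta))=\delta^{+k}.
\end{equation}

Put $\mu=\gamma^{+k}$. The following poset $\bS_{\gamma,k}$ is a variant of the usual one for adding a nonreflecting stationary set. A condition is a pair $p=(\eta_p,h_p)$, where $\eta_p<\mu^+$ and $h_p$ is a coloring from a subset of $\eta_p$ to $\mu$ which is $(\gamma,k)$-admissible at every $\eta\leq\eta_p$ of uncountable cofinality. Put $q\leq p$ if $\eta_q\geq\eta_p$ and $h_q\restrict\eta_p=h_p$. The poset has size $2^\mu$, and $\eta_p$ can always be increased without changing $h_p$.

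The poset $\bS_{\gamma,k}$ is countably closed, since there is no requirement at ordinals of countable cofinality. It is also ${\leq}\mu$-strategically closed. Given the union $p$ of the play so far, the second player responds with $(\eta_p+1,h_p)$, which keeps $\eta_p$ out of the domain. At a limit stage, the ordinals that she has omitted in this way form a club in the supremum. No color reflects there, so the union is a condition.

Let $\Q_\gamma=\prod_{k<\omega}\bS_{\gamma,k}$, with full support, and let $\Q^{<k}_\gamma$ be the product of its first $k$ factors. Under $\GCH$, the poset $\Q_\gamma^{<k}$ has size at most $\gamma^{+k}$, and the product of the remaining factors is ${\leq}\gamma^{+k}$-strategically closed. Forcing with the latter first, one sees that
\begin{equation}\label{eqfactor}
\text{every $\gamma^{+k}$-sequence of ordinals added by $\Q_\gamma$ is added by $\Q_\gamma^{<k}$.}
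\end{equation}

Now let $\P_{\kappa+1}$ be the Easton support iteration whose stage $\mu$ forcing, for cardinals $\mu\leq\kappa$, is defined in $V^{\P_\mu}$ as follows.
\begin{enumerate}
\item[(a)] If $\mu$ is measurable in $V^{\P_\mu}$, force with $\Q_\mu$.
\item[(b)] If $\gamma<\mu<\iota(\gamma)$ for an inaccessible $\gamma$ that is not measurable in $V^{\P_\gamma}$, force with $\J_\mu$.
\end{enumerate}
All other stages are trivial. Let $G$ be $V$-generic for $\P_\kappa$, and let $V'$ be the extension of $V[G]$ by the stage $\kappa$ forcing.

\begin{lemma}\label{lemmafirst}
The model $V'$ satisfies $\GCH$ and has the same cofinalities as $V$. If $\gamma<\kappa$ is inaccessible but not measurable in $V'$, then $\square_\mu$ holds in $V'$ for every cardinal $\mu$ with $\gamma<\mu<\iota(\gamma)$.
\end{lemma}

\begin{proof}
The first statement is proved by the usual induction along the iteration. For each regular $\mu$, there is an intermediate extension by a forcing with a dense set of size at most $\mu$ that contains all $\mu$-sequences of ordinals of $V'$. If $\mu=\gamma^{+k}$ and case (a) occurs at $\gamma$, this forcing is $\P_\gamma*\dot\Q_\gamma^{<k}$, by \eqref{eqfactor} and Fact \ref{factstandard}(1). Otherwise it is the part of the iteration below stage $\mu$, by Fact \ref{factstandard}(1). It follows that no larger regular cardinal acquires cofinality $\mu$. Counting names gives $2^\mu=\mu^+$, and also $\nu^\mu=\nu^+$ for singular $\nu$ of cofinality $\mu$. This yields $\GCH$.

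The stages from $\gamma$ on add no subsets of $\gamma$. So if $\gamma$ is not measurable in $V'$, then it was not measurable after $\P_\gamma$. Hence case (b) occurred at every cardinal between $\gamma$ and $\iota(\gamma)$.
\end{proof}

\subsection{Lifting $j$ through $\P_\kappa$}

Fix a regular $\lambda>\kappa^{+\omega}$, put $\theta=\lambda^+$, and let $j:V\to M$ witness that $\kappa$ is $\theta$-supercompact. Then $M[G]^\theta\subseteq M[G]$ in $V[G]$, and $M$ has no inaccessible cardinal in $(\kappa,\theta]$.

\begin{lemma}\label{lemmameasurable}
The cardinal $\kappa$ is measurable in $V[G]$ and in $M[G]$.
\end{lemma}

\begin{proof}
The two models have the same measures on $\kappa$. Suppose they have none. Then stage $\kappa$ of $j(\P_\kappa)$ is trivial, so the part of $j(\P_\kappa)$ after $\P_\kappa$ is ${\leq}\kappa^+$-strategically closed in $M[G]$, and hence in $V[G]$. Force with it over $V[G]$ and lift $j$ to $V[G]$. The measure derived from the lift is a subset of $P(\kappa)^{V[G]}$, which has size $\kappa^+$. So this measure belongs to $V[G]$, a contradiction.
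\end{proof}

Thus $V'=V[G][g]$, where $g=\langle g_k\mid k<\omega\rangle$ is generic for $\Q=\Q_\kappa$. Let $h_k=\bigcup\{h_p\mid p\in g_k\}$.

\begin{lemma}\label{lemmacolorings}
In $V'$, the following hold for every $k<\omega$.
\begin{enumerate}
\item For each $\beta<\kappa^{+k}$, the set $h_k^{-1}\{\beta\}$ is stationary in $\kappa^{+k+1}$.
\item The coloring $h_k$ is $(\kappa,k)$-admissible at every $\eta<\kappa^{+k+1}$ of uncountable cofinality.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), work in $V[G]$ and let $\dot C$ name a club in $\kappa^{+k+1}$. Below a given condition in $\Q$, build a descending $\omega$-sequence of conditions whose $k$-th coordinates have increasing lengths $\eta_n$, such that each condition after the first forces a point of $\dot C$ between the previous length and its own. The union forces $\eta=\sup_n\eta_n$ into $\dot C$. It can be extended by giving $\eta$ the color $\beta$.

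For (2), the coloring $h_k\restrict\eta$ is admissible at $\eta$ in $V[G]$. If no color reflects at $\eta$ there, then none reflects in $V'$. Otherwise $\cf(\eta)<\kappa$. Since $\Q$ adds no $\kappa$-sequences of ordinals, it then changes neither $R_{h_k}(\eta)$ nor the $k$-largeness of any $\delta<\kappa$.
\end{proof}

In $M$, the iteration $j(\P_\kappa)$ factors as $\P_\kappa*\dot\Q*\dot\P_{\rm tail}$. Since $\kappa$ is measurable in $M[G]$, the tail has no nontrivial stage below $\iota(\kappa)^M>\theta$. So it is ${\leq}\theta$-strategically closed in $M[G][g]$, and also in $V'$. Force over $V'$ to obtain a generic $G_{\rm tail}$ for it, and lift the embedding to
\[
j:V[G]\to M^*=M[G][g][G_{\rm tail}].
\]
By Fact \ref{factstandard}(2), the models $V'$, $V'[G_{\rm tail}]$ and $M^*$ have the same $\theta$-sequences of ordinals.

\subsection{Lifting $j$ through $\Q$}

The natural master condition at coordinate $k$ is a condition only if $\kappa$ is already known to be $k$-large in $V'$. So the degrees of supercompactness have to be recovered one at a time.

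\begin{lemma}\label{lemmasupercompact}
The cardinal $\kappa$ is supercompact in $V'$.
\end{lemma}

\begin{proof}
For $k<\omega$ let
\[
q_k=\Bigl(\sup j[\kappa^{+k+1}],\ \bigcup\{j(h_p)\mid p\in g_k\}\Bigr).
\]
The restriction of $j$ to any set of at most $\theta$ names belongs to $M$. Hence $j\restrict\Q\in M^*$, and so $\langle q_k\mid k<\omega\rangle\in M^*$.

\begin{sublemma}\label{sublemmamaster}
If $\kappa$ is $k$-large in $V'$, then $q_k$ is a condition in $j(\bS_{\kappa,k})$, and it extends $j(p)$ for all $p\in g_k$.
\end{sublemma}

\begin{proof}
Write $\mu=\kappa^{+k}$ and $q_k=(\eta,h)$. Then $\eta$ has cofinality $\mu^+$ in $M^*$, and $\eta<j(\mu^+)$. Each proper initial segment of $h$ is an initial segment of some $j(h_p)$. So it only remains to check that $h$ is $(j(\kappa),k)$-admissible at $\eta$ in $M^*$.

The set $D=\{\sup j[\xi]\mid\xi<\mu^+\text{ a limit}\}$ belongs to $M^*$ and is club in $\eta$. Its members of cofinality $\omega$ are the ordinals $j(\xi)$ with $\cf(\xi)=\omega$. Such an ordinal is in $\dom(h)$ exactly when $\xi\in\dom(h_k)$, and then $h(j(\xi))=j(h_k(\xi))$. By Lemma \ref{lemmacolorings}(1), and since $V'$ and $M^*$ have the same subsets of $\mu^+$, it follows that
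\[
R_h(\eta)^{M^*}=j[\mu].
\]
This set has cofinality $\mu$ in $M^*$. A normal fine measure on $P_\kappa\mu$ is coded by a subset of $\mu^+$, so $\kappa$ is $k$-large in $M^*$. Thus $\delta=\kappa$ witnesses \eqref{eqadmissible}.
\end{proof}

For $k<\omega$ put $\lambda_k=\kappa^{+k}$. Also put $\lambda_\omega=\lambda$ and $\Q^{<\omega}=\Q$. I show by induction on $k\leq\omega$ that $\kappa$ is $\lambda_k$-supercompact in $V'$.

By the inductive hypothesis and Sublemma \ref{sublemmamaster}, the sequence $\langle q_l\mid l<k\rangle$ is a condition in $j(\Q^{<k})$ that lies below the image of every condition in $g\restrict k$. Force below it over $V'[G_{\rm tail}]$, and lift $j$ to $V[G][g\restrict k]$. This forcing is ${\leq}\theta$-strategically closed in $M^*$, so it adds no $\theta$-sequences of ordinals to $V'[G_{\rm tail}]$. Let
\[
U=\{X\in V[G][g\restrict k]\mid X\subseteq P_\kappa\lambda_k\text{ and }j[\lambda_k]\in j(X)\}.
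\]
Then $U$ is a normal fine $\kappa$-complete ultrafilter for the model $V[G][g\restrict k]$. It is a subset of a set of size at most $\theta$ in that model, so $U\in V'$. Moreover, $V[G][g\restrict k]$ contains all $\lambda_k$-sequences of ordinals of $V'$. This is \eqref{eqfactor} if $k<\omega$, and is trivial if $k=\omega$. As $|P_\kappa\lambda_k|=\lambda_k$, it follows that $U$ is a normal fine measure in $V'$.

The case $k=\omega$ shows that $\kappa$ is $\lambda$-supercompact in $V'$, and $\lambda$ was arbitrarily large.
\end{proof}

\subsection{The Magidor iteration}

Work in $V'$. Throughout this subsection and the next, $\gamma^{+k}$ is computed in $V'$. Let $A$ be the set of measurable cardinals below $\kappa$. For $\gamma\in A$ put
\[
K(\gamma)=\{k<\omega\mid\gamma\text{ is $k$-large}\},\qquad d(\gamma)=\sup\{\gamma^{+k}\mid k\in K(\gamma)\}.
\]
The set $K(\gamma)$ is a nonempty initial segment of $\omega$, and $d(\gamma)<\iota(\gamma)$.

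Define a Magidor iteration $\R=\R_\kappa$ on $A$ by recursion. Let $\gamma\in A$. By Lemma \ref{lemmamagidor}, after forcing with $\R_\gamma$ there is, for each $k\in K(\gamma)$, a fine $\gamma$-complete ultrafilter $U_{\gamma,k}$ on $(P_\gamma\gamma^{+k})^{V'}$. Let $\T_\gamma$ be the tree forcing whose $n$-th ultrafilter is $U_{\gamma,k}$, where $k$ is the largest member of $K(\gamma)$ with $k\leq n$. Its conditions are subsets of a set in $V'$ of size $d(\gamma)$, and I use only nice names for them. Thus $\R_{\gamma+1}$ has rank less than $\iota(\gamma)$, and Lemma \ref{lemmamagidor} continues to apply.

Let $H$ be $V'$-generic for $\R$, let $H_\alpha$ be its restriction to $\R_\alpha$, and put $\bar V=V'[H]$. By Lemmas \ref{lemmasupercompact} and \ref{lemmamagidor}, \emph{the cardinal $\kappa$ is strongly compact in $\bar V$.}

\begin{lemma}\label{lemmaiteration}\
\begin{enumerate}
\item If $\gamma\in A$ and $k\in K(\gamma)$, then $\gamma^{+k}$ has cofinality $\omega$ in $\bar V$. Also $|d(\gamma)|\leq\gamma$ in $\bar V$.
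\item If $\mu<\kappa$, then every subset of $\mu$ in $\bar V$ belongs to $V'[H_{\mu+1}]$.
\item Let $\alpha\leq\kappa$, and let $\mu$ be an infinite cardinal of $V'$ with $d(\gamma)\leq\mu$ for all $\gamma\in A\cap\alpha$. Then in $V'$, the poset $\R_\alpha$ is $\mu^+$-c.c.\ and has size at most $\mu^+$.
\item $\bar V$ satisfies $\GCH$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\langle x_n\mid n<\omega\rangle$ be the union of the stems in the stage $\gamma$ generic. By fineness and density, $\bigcup_nx_n=d(\gamma)$. Each $x_n$ has size less than $\gamma$ in $V'$, so $x_n\cap\gamma^{+k}$ is bounded in $\gamma^{+k}$.

(2) The part of the iteration after $\R_{\mu+1}$ has the Prikry property, and it is $\gamma$-directed for $\gamma=\min(A\setminus(\mu+1))$.

(3) Argue by induction on $\alpha$. Suppose first that $A\cap\alpha$ has a largest element $\gamma$. Then $\R_\alpha$ is $\R_\gamma*\dot\T_\gamma$. The second factor has at most $\mu$ stems, and conditions with the same stem are compatible. So $\R_\alpha$ is $\mu^+$-c.c.

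Now suppose that $A\cap\alpha$ is nonempty and has no largest element. Since $|A\cap\alpha|\leq\mu$, among any $\mu^+$ conditions there are $\mu^+$ many that have empty stems from the same $\beta\in A\cap\alpha$ on. Two of these have compatible restrictions to $\beta$. Intersecting their trees at the coordinates from $\beta$ on shows that they are compatible.

In both cases there are at most $\mu$ coordinates, each with at most $(\mu^+)^\mu=\mu^+$ nice names. This gives the bound on the size.

(4) Let $\mu$ be an infinite cardinal of $\bar V$, and put $\alpha=\min(\mu+1,\kappa)$. Let $\mu'$ be the supremum of $\mu$ and the ordinals $d(\gamma)$ for $\gamma\in A\cap\alpha$. If $\mu'>\mu$, then $\mu'=d(\gamma)$ for the largest $\gamma\in A\cap\alpha$. So in all cases $|\mu'|=\mu$ in $\bar V$, by (1). By (2), every subset of $\mu$ has a nice $\R_\alpha$-name. By (3), there are at most $((\mu')^+)^{V'}\leq(\mu^+)^{\bar V}$ such names.
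\end{proof}

\subsection{Verifying the locks and the squares}

By Lemma \ref{lemmaiteration}(3), the forcing $\R$ is $\kappa^+$-c.c. So it preserves each $\kappa^{+k}$.

\begin{lemma}\label{lemmalocksexist}
In $\bar V$, the coloring $h_k$ is a lock at $\kappa^{+k}$ for every $k<\omega$.
\end{lemma}

\begin{proof}
The sets $h_k^{-1}\{\beta\}$ remain stationary by the chain condition. Let $\eta<\kappa^{+k+1}$ have uncountable cofinality in $\bar V$. We may assume that $R_{h_k}^{\bar V}(\eta)$ is nonempty. Then so is $R=R^{V'}_{h_k}(\eta)$. By Lemma \ref{lemmacolorings}(2), there is a $\delta\in A$ with $k\in K(\delta)$ such that in $V'$,
\[
\cf(\eta)=\nu:=\delta^{+k+1}\quad\text{and}\quad\cf(R)=\delta^{+k}.
\]
If $k+1\in K(\delta)$, then $\eta$ would have cofinality $\omega$ in $\bar V$, by Lemma \ref{lemmaiteration}(1). So $k=\max K(\delta)$ and $d(\delta)=\delta^{+k}$.

By Lemma \ref{lemmaiteration}(3), the poset $\R_{\delta+1}$ is $\nu$-c.c. Since $A\cap(\delta,\nu]=\emptyset$, Lemma \ref{lemmaiteration}(2) shows that the rest of the iteration adds no subsets of $\nu$. Hence stationary subsets of $\nu$ are preserved, and $R^{\bar V}_{h_k}(\eta)=R$. Finally, $\delta^{+k}$ has cofinality $\omega$ in $\bar V$. So $R$ has a countable cofinal subset there.
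\end{proof}

\begin{lemma}\label{lemmasquares}
In $\bar V$, if $\gamma<\kappa$ is inaccessible, then $\iota(\gamma)<\kappa$ and $\square_\mu$ holds for every cardinal $\mu$ with $\gamma<\mu<\iota(\gamma)$.
\end{lemma}

\begin{proof}
Such a $\gamma$ is inaccessible in $V'$, and it is not in $A$, since the members of $A$ are singularized. Let $\iota=\iota(\gamma)^{V'}$. Then $\iota<\kappa$ and $A\cap[\gamma,\iota]=\emptyset$. By Lemma \ref{lemmaiteration}, all new subsets of $\iota$ are added by $\R_\gamma$, which is $\gamma^+$-c.c.\ and has size at most $\gamma^+$. So $V'$ and $\bar V$ have the same cardinals in $[\gamma,\iota]$, and $\iota=\iota(\gamma)^{\bar V}$. The sequences given by Lemma \ref{lemmafirst} therefore remain square sequences.
\end{proof}

\subsection{Outer models of $\bar V$}

Let $W$ be an outer model of $\bar V$ in which $\kappa$ is strongly compact. Part (2) of the theorem follows from Lemma \ref{lemmalocksexist} and Corollary \ref{corlock}.

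For part (1), work in $W$ and assume that $2^\kappa>\kappa^+$. Let $i:W\to N$ be the ultrapower by a normal measure on $\kappa$, and put
\[
P=i\bigl((V_\kappa)^{\bar V}\bigr).
\]
Then $P\subseteq W$ is a transitive model of $\ZFC+\GCH$ of height $i(\kappa)$, in which $\kappa$ is inaccessible. By Lemma \ref{lemmasquares} and elementarity, $\iota=\iota(\kappa)^P$ exists, and $P$ satisfies $\square_\mu$ for all of its cardinals $\mu$ with $\kappa<\mu<\iota$.

Let $\nu=(\kappa^{++})^W$. I claim that $\iota\leq\nu$. Suppose instead that $\nu<\iota$. Then $\nu$ is regular but not inaccessible in $P$. By $\GCH$ in $P$, we have $\nu=(\mu^+)^P$ for some $\mu$, and $\mu\geq(\kappa^+)^W$. Let $\langle C_\eta\mid\eta<\nu\text{ a limit}\rangle$ be a $\square_\mu$-sequence of $P$. Since $\nu$ is regular in $W$, the map $\xi\mapsto\otp(C_\xi)$ is constant on some stationary set $S\subseteq\nu$ of ordinals of cofinality $\omega$. By Lemma \ref{lemmareflection}, there is an $\eta<\nu$ of uncountable cofinality such that $S\cap\eta$ is stationary in $\eta$. But the same map is injective on the club of limit points of $C_\eta$. This contradiction proves the claim.

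Since $P(\kappa)^W\subseteq N$, it follows that
\[
\iota(\kappa)^P\leq\nu\leq(2^\kappa)^W\leq(2^\kappa)^N.
\]
By \L o\'s's Theorem, the inaccessible $\gamma<\kappa$ with $\iota(\gamma)^{\bar V}\leq(2^\gamma)^W$ form a set of measure one. This proves Theorem \ref{theoremmain}.\hfill$\Box$

\section{Proof of Theorem \ref{theoremgch}}

I use Usuba's theorem in the following form.

\begin{fact}[{Usuba \cite[Theorem 3.1 and Corollary 3.2]{ADU}}]\label{factusuba}
Suppose $\GCH$ holds, $\kappa$ is strongly compact, and $\theta$ is a cardinal with $\cf(\theta)>\kappa$. Then there is a countably closed $\kappa^+$-c.c.\ forcing that preserves the strong compactness of $\kappa$ and forces $2^\kappa=\theta$.
\end{fact}

Usuba's poset has three factors: fast function forcing at $\kappa$, an Easton support iteration of lottery sums of Cohen posets at inaccessible cardinals below $\kappa$, and $\Add(\kappa,\theta)$. All three are countably closed, and the first two have size $\kappa$. This accounts for the closure and the chain condition in the statement.

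Let $\widetilde V$ be obtained by applying Fact \ref{factusuba} over $\bar V$ with $\theta=\kappa^{+n}$. The forcing preserves each $\kappa^{+k}$. Being countably closed, it preserves stationary sets above $\omega$, so it does not change any of the sets $R_{h_k}(\eta)$. Hence each $h_k$ is still a lock at $\kappa^{+k}$ in $\widetilde V$.

Let $W$ be as in part (1). By Corollary \ref{corlock}, we have $(\kappa^{+n})^W=(\kappa^{+n})^{\widetilde V}$. Since $\widetilde V$ already has that many subsets of $\kappa$, the model $W$ satisfies $2^\kappa\geq\kappa^{+n}$.

For part (2), suppose that $W$ preserves stationary sets above $\omega$, satisfies $\GCH$, and has a strongly compact cardinal $\kappa'$. Then $\kappa'$ is inaccessible in $V$, so $\kappa'\leq\kappa$. The ordinal $(\kappa^{++})^{\widetilde V}$ injects into $P(\kappa)$, so its cardinality in $W$ is at most $(|\kappa|^+)^W$. Therefore, for $\mu=\kappa$ or for $\mu=(\kappa^+)^{\widetilde V}$, the ordinals $\mu$ and $(\mu^+)^{\widetilde V}$ have the same cardinality $\lambda\geq\kappa'$ in $W$. By Lemma \ref{lemmalock}, in $W$ the cardinal $\lambda$ is regular and carries no uniform countably complete ultrafilter. This contradicts the strong compactness of $\kappa'$.\hfill$\Box$

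\section{Conclusion and some open questions}

For supercompact, strong and Woodin cardinals, the Easton theorems cited in the introduction apply to every ground model of $\GCH$. For a strongly compact cardinal, which continuum functions can be forced depends on the ground model. Usuba's theorem says that $2^\kappa$ can always be raised. Theorem \ref{theoremmain} shows that this may require very large failures of $\GCH$ below $\kappa$, and Theorem \ref{theoremgch} shows that proper forcing may be unable to undo it.

The proof of Lemma \ref{lemmalock} uses the preservation of stationary sets only at $\mu$, at $\mu^+$, and at regular cardinals whose cofinality in $W$ exceeds $\rho$. So Theorem \ref{theoremgch}(1) also applies to extensions that singularize cardinals below $\kappa$, provided they preserve stationary sets at these places. Any general method for forcing $\GCH$ at a strongly compact cardinal would have to destroy some of these sets.

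\begin{question}
Is there consistently a strongly compact $\kappa$ such that no forcing at all preserves its strong compactness and forces $2^\kappa=\kappa^+$? Does the consistency of a strongly compact cardinal imply the consistency of a strongly compact cardinal together with $\GCH$?
\end{question}

The construction above locks only countably many cardinals, because the tree forcing at $\gamma$ has only $\omega$ levels with which to singularize the successors of $\gamma$.

\begin{question}
Can $\kappa$ be strongly compact while there is a lock at every regular $\mu\geq\kappa$?
\end{question}

Finally, Corollary \ref{coreaston} says nothing about Easton functions with $F(\kappa)=\kappa^+$.

\begin{question}
If $\GCH$ holds and $\kappa$ is strongly compact, must there be a cofinality-preserving extension in which $\kappa$ is strongly compact, $2^\kappa=\kappa^+$ and $2^{\kappa^+}>\kappa^{++}$?
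\end{question}

\begin{thebibliography}{CFM01}

\bibitem[ADU21]{ADU}
Arthur~W. Apter, Stamatis Dimopoulos, and Toshimichi Usuba.
\newblock Strongly compact cardinals and the continuum function.
\newblock {\em Annals of Pure and Applied Logic}, 172(9), 2021. arXiv:1901.05313.

\bibitem[AG98]{AG}
Arthur~W. Apter and Moti Gitik.
\newblock The least measurable can be strongly compact and indestructible.
\newblock {\em Journal of Symbolic Logic}, 63(4):1404--1412, 1998.

\bibitem[AH01]{AH}
Arthur~W. Apter and Joel~David Hamkins.
\newblock Indestructible weakly compact cardinals and the necessity of supercompactness for certain proof schemata.
\newblock {\em Mathematical Logic Quarterly}, 47(4):563--571, 2001.

\bibitem[Apt22]{Apter}
Arthur~W. Apter.
\newblock Strong compactness, square, {GCH}, and {W}oodin cardinals.
\newblock {\em Journal of Symbolic Logic}, published online 2022.

\bibitem[CFM01]{CFM}
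James Cummings, Matthew Foreman, and Menachem Magidor.
\newblock Squares, scales and stationary reflection.
\newblock {\em Journal of Mathematical Logic}, 1(1):35--98, 2001.

\bibitem[CG15]{CG}
Brent Cody and Victoria Gitman.
\newblock Easton's theorem for {R}amsey and strongly {R}amsey cardinals.
\newblock {\em Annals of Pure and Applied Logic}, 166(9):934--952, 2015.

\bibitem[Cod13]{Cody}
Brent Cody.
\newblock Easton's theorem in the presence of {W}oodin cardinals.
\newblock {\em Archive for Mathematical Logic}, 52:569--591, 2013. arXiv:1207.5822.

\bibitem[Cum10]{Cummings}
James Cummings.
\newblock Iterated forcing and elementary embeddings.
\newblock In {\em Handbook of Set Theory}, pages 775--883. Springer, 2010.

\bibitem[Dim19]{Dim}
Stamatis Dimopoulos.
\newblock Woodin for strong compactness cardinals.
\newblock {\em Journal of Symbolic Logic}, 84(1):301--319, 2019. arXiv:1710.05743.

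\bibitem[Eas70]{Easton}
William~B. Easton.
\newblock Powers of regular cardinals.
\newblock {\em Annals of Mathematical Logic}, 1:139--178, 1970.

\bibitem[FH08]{FH}
Sy-David Friedman and Radek Honzik.
\newblock Easton's theorem and large cardinals.
\newblock {\em Annals of Pure and Applied Logic}, 154(3):191--208, 2008.

\bibitem[FL21]{FLH}
Gunter Fuchs and Chris Lambie-Hanson.
\newblock Separating diagonal stationary reflection principles.
\newblock {\em Journal of Symbolic Logic}, 86(1):262--292, 2021. arXiv:2002.12862.

\bibitem[Git10]{Gitik}
Moti Gitik.
\newblock Prikry-type forcings.
\newblock In {\em Handbook of Set Theory}, pages 1351--1447. Springer, 2010.

\bibitem[Gol16]{GolShelah}
Mohammad Golshani.
\newblock An {E}aston like theorem in the presence of {S}helah cardinals.
\newblock arXiv:1603.02379, 2016.

\bibitem[Gol19]{GolPrikry}
Mohammad Golshani.
\newblock Strongly compact diagonal {P}rikry forcing.
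\newblock arXiv:1912.08509, 2019.

\bibitem[GS08]{GS}
Moti Gitik and Assaf Sharon.
\newblock On {SCH} and the approachability property.
\newblock {\em Proceedings of the American Mathematical Society}, 136(1):311--320, 2008.

\bibitem[Ham00]{Lottery}
Joel~David Hamkins.
\newblock The lottery preparation.
\newblock {\em Annals of Pure and Applied Logic}, 101:103--146, 2000.

\bibitem[Ham03]{Approx}
Joel~David Hamkins.
\newblock Extensions with the approximation and cover properties have no new large cardinals.
\newblock {\em Fundamenta Mathematicae}, 180(3):257--277, 2003.

\bibitem[HS98]{HS}
Joel~David Hamkins and Saharon Shelah.
\newblock Superdestructibility: a dual to {L}aver's indestructibility.
\newblock {\em Journal of Symbolic Logic}, 63(2):549--554, 1998.

\bibitem[Mag76]{Magidor}
Menachem Magidor.
\newblock How large is the first strongly compact cardinal? or a study on identity crises.
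\newblock {\em Annals of Mathematical Logic}, 10(1):33--57, 1976.

\bibitem[Men76]{Menas}
Telis~K. Menas.
\newblock Consistency results concerning supercompactness.
\newblock {\em Transactions of the American Mathematical Society}, 223:61--91, 1976.

\bibitem[Sol74]{Solovay}
Robert~M. Solovay.
\newblock Strongly compact cardinals and the {GCH}.
\newblock In {\em Proceedings of the Tarski Symposium}, pages 365--372. American Mathematical Society, 1974.

\bibitem[ST26]{ST}
Hiroshi Sakai and M.~Catalina Torres.
\newblock On $2$-stationarity of $\mathcal{P}_\kappa\lambda$.
\newblock arXiv:2607.16563, 2026.

\bibitem[You26]{You}
Zhixing You.
\newblock The generalized continuum hypothesis above a strongly compact cardinal.
\newblock arXiv:2610.07537, 2026.

\end{thebibliography}

\end{document}
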